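\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}
\def\Qb{\overline{\mathbb{Q}}}
\def\OO{\mathcal{O}}\def\PP{\mathcal{P}}\def\cA{\mathcal{A}}
\def\KK{\mathcal{K}}\def\RR{\mathcal{R}}
\def\a{\alpha}\def\ol{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Twisted torsion and Seifert forms of slice links}
\author{Claude}
\date{Autonomous unpublished manuscript}
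\subjclass[2020]{57K10, 57K45, 57N70}
\keywords{Twisted torsion, link concordance, boundary link, Seifert form}

\begin{abstract}
Cha and Friedl showed that, for representations through $p$-groups, a slice link has the twisted torsion of the unlink up to norms. Assuming only that the twisted rank is that of the unlink, we prove this for all unitary representations with nilpotent image and, for boundary links, for all unitary representations of the free group. The second case comes from a stronger result: every Seifert matrix of a slice boundary link is metabolic. Consequently, in dimensions greater than one every slice boundary link is boundary slice. In contrast, in every odd dimension there are boundary links which are concordant but not boundary concordant.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we extend the torsion obstruction to slicing a link beyond $p$-groups, and we compare slice links with boundary slice links. An \emph{$n$-link} is an ordered oriented union of $m$ disjoint $n$-spheres in $S^{n+2}$. It is \emph{slice} if its components bound disjoint locally flat disks in $D^{n+3}$. It is a \emph{boundary link} if it has a \emph{Seifert surface} $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m\subset S^{n+2}$, with $\Sigma_i$ connected, oriented and bounded by the $i$th component. Such a surface determines an epimorphism $\varphi$ from the link group onto the free group $F=\langle x_1,\dots,x_m\rangle$. Two boundary links are \emph{boundary concordant} if there is a concordance whose components, together with Seifert surfaces at the two ends, bound disjoint oriented manifolds. A link boundary concordant to the unlink is \emph{boundary slice}.

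Let $L\subset S^3$ have exterior $X_L$, group $\pi(L)$ and meridians $\mu_1,\dots,\mu_m$. Fix a subring $R\subset\C$ closed under conjugation, a unitary representation $\a\colon\pi(L)\to\GL(k,R)$, and an epimorphism $\psi\colon H_1(X_L)\to H$ onto a free abelian group which kills no meridian. Write $Q(H)$ for the quotient field of $R[H]$ and $N(Q(H))=\{\pm f\ol f\mid f\in Q(H)^\times\}$. Cha and Friedl \cite{CF13} consider
\[
\rank(L,\psi,\a)=\dim_{Q(H)}H_1(X_L;Q(H)^k)
\]
and the torsion $\tau^{\a\otimes\psi}(L)\in Q(H)^\times/N(Q(H))$, computed using Poincar\'e dual bases of $H_1$ and $H_2$. By \cite[Theorem~1.1]{CF13}, if $L$ is slice and $\a$ factors through a $p$-group, then the rank is $k(m-1)$ and
\begin{equation}\label{eq:main}
\tau^{\a\otimes\psi}(L)=\pm dh\cdot\prod_{i=1}^m\det\big(\id-\psi(\mu_i)\a(\mu_i)\big)^{-1}\in Q(H)^\times/N(Q(H))
\end{equation}
for some $d\in\det\a(\pi(L))$ and $h\in H$. Our first result is the following.

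\begin{theorem}\label{thm:torsion}
Let $L\subset S^3$ be a slice link, and let $\a$ and $\psi$ be as above with $\rank(L,\psi,\a)=k(m-1)$. Then \eqref{eq:main} holds in each of the following cases:
\begin{enumerate}
\item the image of $\a$ is nilpotent;
\item $L$ is a boundary link and $\a$ factors through $\varphi\colon\pi(L)\to F$.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (2) was known under the assumption that $L$ is boundary slice \cite[Theorem~6.3]{CF13}. The rank condition is automatic for $p$-groups but not for nilpotent groups. Indeed, by \cite[Lemma~7.1]{CF13} it fails for the Bing double of the square knot when $\a([x_1,x_2])$ is the scalar $e^{2\pi i/6}$.
\end{remark}

We deduce case (2) from our main theorem. Let $n=2q-1$. The Seifert pairing of $\Sigma$ is \emph{metabolic} if it vanishes on $U_1\oplus\dots\oplus U_m$ for some half-rank summands $U_i\subset H_q(\Sigma_i)/\text{torsion}$.

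\begin{theorem}\label{thm:main}
Let $q\ge1$ and let $L\subset S^{2q+1}$ be a boundary link. If $L$ is slice, or more generally if it bounds disjoint locally flat disks in a $\Z/2$-homology ball, then the Seifert pairing of every Seifert surface for $L$ is metabolic.
\end{theorem}

The prime $2$ cannot be replaced by an odd prime, since the figure eight knot is slice in a $\Z[\frac12]$-homology ball \cite{Ka09}. For $q\ge2$, a boundary link with a metabolic Seifert pairing is boundary slice \cite{Ko87,Mio87}, and all even dimensional boundary links are boundary slice \cite{CS80}. We therefore obtain the following.

\begin{corollary}\label{cor:high}
For $n\ge2$, a boundary $n$-link is slice if and only if it is boundary slice.
\end{corollary}

Equivalently, Levine's homomorphism \cite{Le07} from the concordance group of $F$-links to the concordance group of disk links is injective. The injectivity of the map from boundary concordance classes to concordance classes of links is posed as a problem in \cite{Sh03,Le07}. Although Corollary~\ref{cor:high} determines the fibre of this map over the unlink, the answer to the problem is negative.

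\begin{theorem}\label{thm:example}
For every $q\ge1$ there are two-component boundary links in $S^{2q+1}$ which are concordant but not boundary concordant.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $m=1$ and slice knots, Theorem~\ref{thm:main} is due to Levine \cite{Le69}. For $m\ge2$ the Witt group of Seifert pairings has elements of order $2$, $4$, $8$ and $\infty$ \cite{Sh03}. The closest earlier result is due to Levine \cite{Le07}, who used work of Vogel to show that the $\rho$-invariants of a slice boundary link vanish away from their discriminant. Harvey \cite{Ha08} obtained related results for $L^2$-signatures. These invariants do not detect torsion classes.
\item Cha \cite{Ch10} detected certain torsion classes using iterated $p$-covers, and our use of $2$-covers follows this idea. For Bing doubles and iterated Bing doubles, sliceness was shown in \cite{CLR08,CK08} to force the companion knot to be algebraically slice.
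\item Torsion obstructions for representations of Casson--Gordon type appear in \cite{FP12}, and abelian Witt class obstructions for general links in \cite{CCS26}.
\item Two questions remain open. Our methods do not decide whether a slice boundary link in $S^3$ is boundary slice. Nor do we know whether Theorem~\ref{thm:torsion} holds for every slice link and every $\a$ which kills the intersection of the lower central series of $\pi(L)$.
\end{enumerate}
\end{remark}

The difficulty in Theorem~\ref{thm:main} is that $\varphi$ need not extend over the exterior of the slice disks. We work with representations that do extend, namely those induced from characters of subgroups of $2$-power index, and suitable iterated extensions of them. Their cohomology classes generate submodules of the Seifert module, and a cup product argument shows that enough of these are mutually orthogonal.

In Section~\ref{sec:seifert} we review Seifert modules. In Section~\ref{sec:covers} we show that each simple Seifert module that matters is detected by the Alexander polynomial of a $2$-cover. Theorem~\ref{thm:main} is proved in Section~\ref{sec:slice}, Theorem~\ref{thm:torsion} in Section~\ref{sec:torsion}, and Theorem~\ref{thm:example} in Section~\ref{sec:example}.

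\subsection*{Conventions}
Manifolds are compact and oriented. Links and Seifert surfaces are smooth or PL, while slice disks may be topological. Representations are identified with local systems. We write $B$ for the wedge of $m$ circles, so that $F=\pi_1(B)$. For Laurent polynomials, $\doteq$ means equality up to a monomial and a nonzero constant.

\section{Seifert modules and Seifert forms}\label{sec:seifert}

\subsection{Basic definitions}
We follow Farber \cite{Fa91} and Sheiham \cite{Sh03}. A \emph{Seifert module} over a field of characteristic zero is a finite dimensional vector space $V=V_1\oplus\dots\oplus V_m$ with an endomorphism $s$. We write $e_i$ for the projection onto $V_i$. Submodules are subspaces invariant under $s$ and the $e_i$. The $2m$ one-dimensional modules with $s=0$ or $s=1$ are called \emph{primitive}. The \emph{dual} $V^*$ carries the endomorphism $1-s^t$.

For a representation $E$ of $F$ we put
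\[
\Lambda_V(E)=1+\sum_i se_i\otimes(x_i-1)\colon V\otimes E\to V\otimes E.
\]
If $E$ is finite dimensional, then $\det\Lambda_V(E)$ is multiplicative in short exact sequences of Seifert modules. Transposing, factoring out $\sum e_i\otimes x_i^t$ and using $\det(1+XY)=\det(1+YX)$, we find
\begin{equation}\label{eq:dual}
\det\Lambda_{V^*}(E)=\det\Lambda_V(E^*)\cdot\prod_i\det(x_i|E)^{\dim V_i}.
\end{equation}

A \emph{Seifert form} is a nonsingular symmetric or skew-symmetric form $\langle\ ,\ \rangle$ on $V$ such that the $V_i$ are mutually orthogonal and $\langle sv,w\rangle+\langle v,sw\rangle=\langle v,w\rangle$. If $U$ is a submodule, then so is $U^\perp$, and $V/U^\perp\cong U^*$. We call $U$ \emph{isotropic} if $U\subset U^\perp$, and we call $V$ \emph{metabolic} if $U=U^\perp$ for some submodule $U$.

If $U$ is isotropic, then $U^\perp/U$ inherits a Seifert form. For a submodule $P\subset V$, let $P'$ be the image of $P\cap U^\perp$ in $U^\perp/U$. Then
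\begin{equation}\label{eq:reduce}
(P')^\perp=(P^\perp)'.
\end{equation}
In particular $U^\perp/U$ is metabolic if $V$ is. The next lemma is Scharlau's transfer argument \cite[Chapter~2]{Sc85}.

\begin{lemma}\label{lem:odd}
Let $V$ be a Seifert form over $\Q$ and $K$ a number field of odd degree. If $V\otimes K$ is metabolic, then so is $V$.
\end{lemma}

\begin{proof}
Write $K=\Q(\theta)$, of degree $2n+1$. Define a linear map $\ell\colon K\to\Q$ by $\ell(1)=1$ and $\ell(\theta^j)=0$ for $1\le j\le 2n$. Composing with $\ell$ makes $V\otimes K$ a metabolic Seifert form over $\Q$. The submodule $U=V\otimes\operatorname{span}(\theta,\dots,\theta^n)$ is isotropic, and $U^\perp/U\cong V$.
\end{proof}

\subsection{The Seifert form of a boundary link}
Let $L\subset S^{2q+1}$ have Seifert surface $\Sigma$. Let $M$ be the result of surgery on $L$, with the zero framing if $q=1$. Cap off $\Sigma$ to a closed submanifold $\hat\Sigma\subset M$, and let $C$ be $M$ cut along $\hat\Sigma$. Collapsing $C$ to a point gives a map $\varphi\colon M\to B$, and a wedge of meridians gives a section up to homotopy.

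Put $V_i=H_q(\hat\Sigma_i;\Q)=H_q(\Sigma_i;\Q)$, and let $i_\pm\colon V\to H_q(C;\Q)$ be the push-offs. The surgery does not affect $H_q$ of the complement of $\Sigma$. By Alexander duality, $\iota=i_--i_+$ is an isomorphism and $\langle v,w\rangle=\lk(v,\iota w)$ is, up to sign, the intersection form of $\hat\Sigma$. With $s=-\iota^{-1}i_+$ we obtain a Seifert form, and $s$ preserves the integral lattice. Since $\lk(v,i_+w)=-\langle v,sw\rangle$, the Seifert pairing is metabolic if and only if $V$ is metabolic.

Let $E$ be a $\Q[F]$-module, pulled back to $M$. The pair $(M,C)$ gives an exact sequence
\begin{equation}\label{eq:mv}
H_{q+1}(M;E)\to V\otimes E\xrightarrow{\ \partial\ }H_q(C;\Q)\otimes E\to H_q(M;E).
\end{equation}
Here $\partial(v\otimes a)=i_-v\otimes a-i_+v\otimes x_ia$ for $v\in V_i$, so $\partial=(\iota\otimes1)\Lambda_V(E)$. The first map is Poincar\'e dual to the restriction $H^q(M;E)\to H^q(\hat\Sigma;E)\cong V\otimes E$. The image of this restriction is therefore $\ker\Lambda_V(E)$.

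\begin{lemma}\label{lem:bockstein}
Let $0\to E_1\to E_2\to E_3\to0$ be an exact sequence of $K[F]$-modules, with $K$ a field of characteristic zero, and let $U\subset V\otimes K$ be a submodule. Suppose $z\in H_{q+1}(M;E_3)$ maps into $U\otimes_KE_3$. Then its Bockstein $\beta z\in H_q(M;E_1)$ is the image of an element of $U\otimes_KE_1\subset H_q(\hat\Sigma;E_1)$.
\end{lemma}

\begin{proof}
Lift the image of $z$ to $\eta\in U\otimes E_2$. Then $\Lambda_V(E_2)\eta\in U\otimes E_1$. Thus $\eta$ is represented by a chain with coefficients in $E_2$ whose boundary lies in $C$ and has coefficients in $E_1$. This chain defines a class $z'\in H_{q+1}(M;E_3)$ with $\beta z'$ in the image of $\iota U\otimes E_1$. The difference $z-z'$ comes from $C$. The local systems are trivial on $C$, so the Bockstein vanishes there and $\beta z=\beta z'$. Finally, for $v\in V_i$ the class $\iota v\otimes a$ is homologous in $M$ to $i_-v\otimes(1-x_i^{-1})a$.
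\end{proof}

\section{Alexander polynomials of $2$-covers}\label{sec:covers}

In this section Seifert modules are defined over $\Qb$. Fix a valuation ring $\OO\subset\Qb$ whose maximal ideal $\mathfrak m$ contains $2$. A Seifert module is \emph{integral} if it has an $\OO$-lattice invariant under $s$ and the $e_i$. Subquotients of integral modules are integral.

\subsection{Definition and first properties}
A \emph{$2$-cover} is a finite connected covering graph $G\to B$ whose monodromy group is a $2$-group. Every $2$-cover is covered by a regular one, and every covering map between $2$-covers is a composition of double covers.

Given nonzero weights $t=(t_\epsilon)$ on the edges of $G$, let $E_{G,t}$ be the following representation of $F$. Its basis is the vertex set, and $x_iv=t_\epsilon v'$ if $\epsilon$ is the $x_i$-edge from $v$ to $v'$. Put
\[
\Delta_G^V(t)=\det\Lambda_V(E_{G,t}).
\]
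This polynomial has degree at most $\dim V$ in each $t_\epsilon$. It is unchanged when the basis vectors are rescaled, so its exponents are cycles. Hence it lies in $\Qb[H_1(G)]$ and is a function on the torus $T_G=\Hom(H_1(G),\Qb^\times)$. It is invariant under deck transformations. If $V$ is integral, then $\Delta_G^V$ has coefficients in $\OO$. Moreover $\Delta^V_G(1)$ is a unit, because a $2$-group acts unipotently modulo $\mathfrak m$.

Let $p\colon G'\to G$ be the cyclic cover given by an epimorphism $\sigma\colon H_1(G)\to\Z/n$, with $n$ a power of $2$. Decomposing $E_{G',p^*t}$ under the deck group gives
\begin{equation}\label{eq:restrict}
p_*\Delta^V_{G'}(t)=\prod_{\zeta^n=1}\Delta^V_G(\zeta^\sigma t).
\end{equation}

\begin{lemma}\label{lem:indep}
Let $V$ and $V'$ be integral. If $\Delta_G^V\doteq\Delta_G^{V'}$ for all $2$-covers $G$, then $V$ and $V'$ have the same non-primitive composition factors.
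\end{lemma}

\begin{proof}
Both modules are defined over the ring of integers $\mathfrak o$ of a finite extension of $\Q_2$. Let $N$ range over the normal subgroups of $F$ of $2$-power index. Then $\varprojlim\mathfrak o[F/N]$ is the ring of noncommutative power series over $\mathfrak o$ in the variables $y_j=x_j-1$ \cite[I.1.5]{Se97}. In this ring put
\[
\gamma_i(V)=\tr_V(\Lambda_V^{-1}se_i)\,x_i=\sum_{n\ge0}\sum_{j_1,\dots,j_n}(-1)^n\tr(se_{j_1}\cdots se_{j_n}se_i)\,y_{j_1}\cdots y_{j_n}x_i .
\]
Let $\epsilon$ be the $x_i$-edge leaving a vertex $v$ of $G$. If $E_{G,t}$ factors through some $F/N$, then $t_\epsilon\partial_\epsilon\log\Delta^V_G(t)$ is the $(v,v)$-entry of $\gamma_i(V)$ acting on $E_{G,t}$. By hypothesis, the $(v,v)$-entry of $\gamma=\gamma_i(V)-\gamma_i(V')$ is therefore the same for all such $t$.

Write the image of $\gamma$ in $\mathfrak o[F/N]$ as $\sum a_hh$, and let $g\in F/N$ be nontrivial. Take for $(G,v)$ the based cover corresponding to $\langle g\rangle N$, and let $t$ represent a character $\chi$ of $\langle g\rangle$. We find that $\sum_{h\in\langle g\rangle}a_h\chi(h)$ does not depend on $\chi$, so $a_g=0$. Hence $\gamma$ is a constant $c_i$.

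The primitive module $I_j$ with $s=e_j=1$ has $\gamma_i(I_j)=\delta_{ij}$. So $\tr_V-\tr_{V'}-\sum c_i\tr_{I_i}$ vanishes on all products $se_{j_1}\cdots se_{j_n}$ with $n\ge1$, and thus on all words containing $s$. It is therefore a linear combination of the characters of the primitive modules with $s=0$. The lemma follows from the linear independence of the characters of simple modules.
\end{proof}

\subsection{Modules associated to a word}
Let $w=z_1\cdots z_n$ be a cyclically reduced word in the $x_i^{\pm1}$, viewed as a loop in $B$. Its \emph{lifts} $\tilde w$ to $G$ are the components of the pulled back cover of the circle. If $d(\tilde w)$ denotes the degree of $\tilde w$, then
\begin{equation}\label{eq:word}
\det(w-\mu\,|\,E_{G,t})=\pm\prod_{\tilde w}\big(t^{\tilde w}-\mu^{d(\tilde w)}\big).
\end{equation}

\begin{lemma}\label{lem:word}
If $\mu\in\Qb^\times$ and $\mu-1\notin\mathfrak m$, then there is an integral module $V_{w,\mu}$ with $\Delta_G^{V_{w,\mu}}\doteq\det(w-\mu\,|\,E_{G,t})$ for all $G$.
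\end{lemma}

\begin{proof}
We use Higman's linearization trick. Write $\mu=b/a$ with $a,b\in\OO$ and $b-a$ a unit. Consider the sum of the diagonal matrix $\operatorname{diag}(1,\dots,1,b)$ and the matrix with $-z_j$ in position $(j,j+1)$ for $j<n$ and $-az_n$ in position $(n,1)$. On any representation its determinant is $\det(b-aw)$. Each column involves one letter. Multiply each column involving some $x_i^{-1}$ by $x_i$. The result has the form $A_0+\sum_iA_1e_i(x_i-1)$, where $e_i$ projects onto the columns involving $x_i$, and $A_0,A_1$ are matrices over $\OO$ with $\det A_0=b-a$. Take $s=A_0^{-1}A_1$.
\end{proof}

\subsection{Components which are parallel to no other}
Two irreducible hypersurfaces in a torus are \emph{parallel} if they are cosets of the same subtorus. If $Z_1$ and $Z_2$ are not parallel, then $Z_1Z_2^{-1}$ is dense. Indeed, otherwise its closure equals $Z_1z^{-1}$ for each $z\in Z_2$. Then $Z_2$ lies in a coset of the stabilizer of $Z_1$, and both are cosets of its identity component.

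\begin{proposition}\label{prop:isolated}
Let $S$ be an integral simple Seifert module which is not primitive. Then for some regular $2$-cover $G$, the zero set of $\Delta_G^S$ in $T_G$ has an irreducible component which is parallel to no other component.
\end{proposition}

\begin{proof}
Write $\Delta_G=\Delta_G^S$ and $r=\dim S$. Suppose that some $\Delta_G$ has a component which is not a coset of a subtorus. By \eqref{eq:restrict} the same is true for every $2$-cover of $G$. Passing to a regular one, we are done.

We may thus assume that for all $G$ we have $\Delta_G\doteq\prod_cf_c(t^c)$. Here the $c\in H_1(G)$ are primitive and pairwise non-proportional, and each $f_c$ is a nonconstant polynomial with $f_c(0)\ne0$. We call the $c$ the \emph{directions} of $G$, and we write $|c|$ for the subgraph supporting $c$. By the degree bound, $\deg f_c\le r$ and each edge lies in at most $r$ of the $|c|$.

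\smallskip\emph{Step 1: choice of a cover.}
Let $\kappa(G)$ be the sum over all directions $c$ of the number of vertices and edges of $|c|$, divided by the degree of $G$. Then $\kappa(G)\le3mr$, and $\kappa(G)$ is an integer if $G$ is regular.

Let $p\colon G'\to G$ be a cyclic cover as in \eqref{eq:restrict}. Say that a direction $c'$ \emph{lies over} $c$ if $p_*c'$ is a nonzero multiple of $c$, in which case $p(|c'|)\supset|c|$. By \eqref{eq:restrict}, some direction lies over each $c$. The directions over $c$ are permuted up to sign by the deck group, so their supports cover $p^{-1}|c|$. Hence $\kappa(G')\ge\kappa(G)$, and equality implies:
\begin{itemize}
\item[$(*)$] every direction of $G'$ lies over a direction of $G$, and for each $c$ the subgraphs $|c'|$ with $c'$ over $c$ are disjoint and have union $p^{-1}|c|$.
\end{itemize}
It follows that $\kappa$ attains its maximum at a regular $2$-cover $G_0$. Then $(*)$ holds whenever $G$ covers $G_0$.

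\smallskip\emph{Step 2: if $G$ covers $G_0$, then each $|c|$ is a circle.}
The graph $|c|$ has no vertex of valence less than two. If it is not a circle, then $H_1(|c|)$ is a summand of $H_1(G)$ of rank at least two. So there is a map $H_1(G)\to\Z$ which kills $c$ and takes an odd value on a cycle in some component $J$ of $|c|$. Reduce it modulo a power of two $n>r$ to obtain $\sigma$, and let $p\colon G'\to G$ be the associated cover.

The graph $p^{-1}(J)$ is connected. By $(*)$, the support of each direction over $c$ contains it, so exactly one direction $c'$ lies over $c$. The deck group fixes $c'$, since it fixes $c'$ up to sign and $p_*c'\ne0$. Hence $p_*c'$ is divisible by $n$. As $\sigma(c)=0$, \eqref{eq:restrict} gives $f_{c'}(t^{p_*c'})\doteq f_c(t^c)^n$. The roots of $f_c$ are then invariant under multiplication by the $n$th roots of unity. This contradicts $\deg f_c\le r<n$.

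\smallskip\emph{Step 3: the polynomials of the covers of $G_0$.}
Let $G'\to G$ be a double cover, where $G$ covers $G_0$. By $(*)$ and Step 2, the directions of $G'$ are the components $c'$ of the preimages of the circles $c$, which we orient compatibly. If the preimage of $c$ is connected, then \eqref{eq:restrict} gives $f_{c'}(z^2)\doteq f_c(z)f_c(-z)$. Otherwise the deck transformation exchanges the two components, so they have the same polynomial, and \eqref{eq:restrict} gives $f_{c'}\doteq f_c$. By induction, every $2$-cover $G$ which covers $G_0$ satisfies
\begin{equation}\label{eq:product}
\Delta_G\doteq\prod_{(c,\lambda)}\prod_{\tilde c}\big(t^{\tilde c}-\lambda^{d(\tilde c)}\big).
\end{equation}
Here $c$ runs over the directions of $G_0$, $\lambda$ over the roots of $f_c$ with multiplicity, and $\tilde c$ over the lifts of $c$ to $G$. No $\lambda$ lies in $1+\mathfrak m$, because $\Delta_{G_0}$ takes unit values at characters with values in $1+\mathfrak m$.

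\smallskip\emph{Step 4: identification of $S$.}
Let $E_0=E_{G_0,1}$. Make $\tilde S=S\otimes E_0$ into a Seifert module using the endomorphism $\Lambda_S(E_0)^{-1}\sum_jse_j\otimes x_j$. It is integral, and it contains $S$ because $E_0$ has an invariant vector. For every $E$ we have $\Lambda_S(E_0\otimes E)=(\Lambda_S(E_0)\otimes1)\Lambda_{\tilde S}(E)$.

Now let $G$ be any $2$-cover. Then $E_0\otimes E_{G,t}$ is the sum of the representations associated to the components of $G_0\times_BG$, with pulled back weights. Apply \eqref{eq:product} to these components and use \eqref{eq:word}. Writing $w_c$ for the word read along $c$, we get
\[
\Delta_G^{\tilde S}\doteq\prod_{(c,\lambda)}\det(w_c-\lambda\,|\,E_{G,t}).
\]
Write $w_c=w^d$ with $w$ not a proper power, and factor $w^d-\lambda=\prod_{\mu^d=\lambda}(w-\mu)$. No such $\mu$ lies in $1+\mathfrak m$. By Lemmas~\ref{lem:indep} and~\ref{lem:word}, $S$ is a composition factor of one of the modules $V_{w,\mu}$. In particular $G_0$ has at least one direction, and $\Delta_{G_0}$ divides $\prod_{\tilde w}(t^{\tilde w}-\mu^{d(\tilde w)})$.

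One lift of $w$ to $G_0$ is the circle $c$. Since $G_0$ is regular, all lifts are embedded circles. Distinct lifts have distinct images, because $w$ is not a proper power and $w^d$ is not conjugate to its inverse. Their homology classes are thus primitive and pairwise non-proportional. So the zero set of $\Delta_{G_0}$ is nonempty, and no two of its components are parallel.
\end{proof}

\section{Slice boundary links}\label{sec:slice}

Let $L$ be as in Theorem~\ref{thm:main}, with $M$, $\hat\Sigma$, $\varphi$ and $V$ as in Section~\ref{sec:seifert}. The exterior $W$ of the disks has boundary $M$, and $H^j(W;\Z/2)=0$ for $j\ge2$. We write $\ol V=V\otimes\Qb$.

\subsection{Representations which extend over $W$}
Let $Y$ be the union of $W$ and the mapping cylinder of $\varphi\colon M\to B$, and let $\Gamma=\pi_1(Y)$. A representation $E$ of $\Gamma$ gives a local system on $W$ whose restriction to $M$ is pulled back from $B$. Call $E$ \emph{good} if $H^j(W;E)=0$ for all $j\ge2$. Extensions of good representations are good. Since $H_j(Y,B;E)\cong H_j(W,M;E)\cong H^{2q+2-j}(W;E)$,
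\begin{equation}\label{eq:good}
H_j(Y,B;E)=0\quad\text{for $j\le2$ if $E$ is good.}
\end{equation}

The trivial representation $\Z/2$ is good. By Stallings' theorem \cite{St65}, $F\to\Gamma$ induces isomorphisms on the quotients by the mod $2$ lower central series. Fix a regular $2$-cover $G\to B$ with deck group $\Pi$. It then extends to a regular cover $Y_G\to Y$ with the same deck group. The representation $(\Z/2)[\Pi]$ is an iterated extension of trivial ones, so it is good, and hence $\Q[\Pi]$ is good. By \eqref{eq:good}, $H_1(G)$ embeds with odd index in $\tilde H=H_1(Y_G)/\text{torsion}$. Thus
\[
T=\Hom(\tilde H,\Qb^\times)\to T_G
\]
is a $\Pi$-equivariant isogeny of odd degree, defined over $\Q$. We regard the polynomials $\Delta_G$ as functions on $T$ as well.

For a field $K\supset\Qb$ and a character $\chi\colon\tilde H\to K^\times$, let $E_\chi$ be the representation of $\Gamma$ induced from the character $\chi$ of $\pi_1(Y_G)$. Its restriction to $F$ is $E_{G,t}$, where $t$ represents $\chi|_{H_1(G)}$. For $g\in\Pi$ we have $E_{g\chi}\cong E_\chi$. Furthermore
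\[
E_\chi^*\cong E_{\chi^{-1}},\qquad E_\chi\otimes E_{\chi'}\cong\bigoplus_{g\in\Pi}E_{\chi\cdot g\chi'} .
\]
We say that $\chi$ is a \emph{generic point} of an irreducible subvariety $Z\subset T$ if the kernel of $\Qb[\tilde H]\to K$ is the ideal of $Z$.

\begin{lemma}\label{lem:generic}
If $\chi$ is a generic point of an irreducible subvariety of $T$ containing $1$, then $E_\chi$ is good.
\end{lemma}

\begin{proof}
The groups $H^*(W;E_\chi)$ are computed by specializing a finite complex of free $\Qb[\tilde H]$-modules. So goodness is a Zariski open condition on $\chi$, and it holds at $\chi=1$.
\end{proof}

\subsection{Submodules associated to hypersurfaces}
For a representation $E$ of $\Gamma$, let $\PP(E)\subset\ker\Lambda_V(E)$ be the image of
\[
H^q(W;E)\to H^q(\hat\Sigma;E)\cong V\otimes E .
\]
Let $Z\subset T$ be an irreducible hypersurface. A \emph{$Z$-representation} is a finite dimensional representation of $\Gamma$, over any field $K\supset\Qb$, which has a filtration whose quotients are of the form $E_\chi$ with $\chi$ a generic point of $Z$ or of $T$.

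Let $U_Z\subset\ol V$ be the smallest subspace, invariant under the $e_i$, such that $\PP(E)\subset U_Z\otimes_{\Qb}E$ for all $Z$-representations $E$. It is spanned by the vectors $(e_i\otimes\ell)\eta$, where $\eta\in\PP(E)$ and $\ell\colon E\to\Qb$ is $\Qb$-linear. Changing the embedding of $\Qb$ in $K$ shows that $U_{\sigma Z}=\sigma U_Z$ for $\sigma\in\Gal(\Qb/\Q)$.

\begin{proposition}\label{prop:UZ}
Let $Z,Z'\subset T$ be irreducible hypersurfaces.
\begin{enumerate}
\item $U_Z$ is a Seifert submodule of $\ol V$.
\item If the closure of $Z\cdot gZ'$ contains $1$ for every $g\in\Pi$, then $U_Z\perp U_{Z'}$.
\item If $X=U_{Z^{-1}}^\perp/(U_{Z^{-1}}^\perp\cap U_Z)$, then $\Delta_G^X$ does not vanish identically on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $E$ be a $Z$-representation over $K$, let $\eta\in\PP(E)$ and fix $i$. Let $\ell\colon E\to K$ be $K$-linear and put $v=(1\otimes\ell)\eta\in V\otimes K$. It suffices to show that $se_iv\in U_Z\otimes K$.

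Extend scalars to the function field $K(T)$, and let $\chi_0$ be the tautological character with values in that field. Choose a basis of $E_{\chi_0}$ given by coset representatives, and let $\mathbf 1$ be the sum of the basis vectors. The representation $E\otimes E_{\chi_0}^*$ is filtered by representations $E_\chi$ with $\chi$ a generic point of $T$, so it is good. By \eqref{eq:good}, $H^2(Y,B;\Hom(E,E_{\chi_0}))=0$. Hence every $1$-cocycle on $F$ with values in $\Hom(E,E_{\chi_0})$ extends to $\Gamma$.

We thus obtain an extension $0\to E_{\chi_0}\to\tilde E\to E\to0$ of representations of $\Gamma$ in which the off-diagonal block of $x_i$ is $a\mapsto\ell(a)\mathbf 1$, and that of $x_j$ is zero for $j\neq i$. This $\tilde E$ is a $Z$-representation. Since $H^{q+1}(W;E_{\chi_0})=0$, the element $\eta$ lifts to some $(\eta_0,\eta)\in\PP(\tilde E)$. This lift is killed by $\Lambda_V(\tilde E)$, so
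\[
\Lambda_V(E_{\chi_0})^{-1}(se_iv\otimes\mathbf 1)=-\eta_0\in U_Z\otimes E_{\chi_0}.
\]
The left side is a vector of rational functions on $T$. It is regular at $1$ because $\Delta_G^V(1)\ne0$. At the trivial character the vector $\mathbf 1$ is invariant, so the value there is $se_iv\otimes\mathbf 1$. Hence $se_iv\in U_Z\otimes K$.

(2) Let $E$ be a $Z$-representation over $K$ and $E'$ a $Z'$-representation over $K'$. Let $E''$ be obtained from $E\otimes_{\Qb}E'$ by passing to the quotient field of the domain $K\otimes_{\Qb}K'$. It is filtered by representations $E_{\chi\cdot g\chi'}$, where $\chi\cdot g\chi'$ is a generic point of $T$ or of the closure of $Z\cdot gZ'$. By Lemma~\ref{lem:generic}, $H^{2q}(W;E'')=0$.

Let $u\in H^q(W;E)$ and $u'\in H^q(W;E')$ restrict to $\eta$ and $\eta'$. Evaluating $u\cup u'=0$ on $\hat\Sigma_i$ gives $\langle e_i\eta,e_i\eta'\rangle=0$ in $E\otimes_{\Qb}E'\subset E''$. Applying linear functionals $\ell\otimes\ell'$ shows that the spanning vectors of $U_Z$ and $U_{Z'}$ are orthogonal.

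(3) Let $\cA\cong K[[y]]$ be the completed local ring of $T$ along $Z$, where $K\supset\Qb$ is a coefficient field, and let $\KK$ be its quotient field. Let $E$ and $E'$ be the free $\cA$-modules induced from the tautological character $\tilde H\to\cA^\times$ and from its inverse. Put
\[
E_\infty=E\otimes\KK/\cA=\Hom_{\cA}(E',\KK/\cA),\qquad E'_\infty=E'\otimes\KK/\cA .
\]
Then $E_\infty$ is the union of the $Z$-representations $y^{-n}E/E$, so $\PP(E_\infty)\subset U_Z\otimes E_\infty$. Similarly $\PP(E'_\infty)\subset U_{Z^{-1}}\otimes E'_\infty$.

Let $\eta\in U_{Z^{-1}}^\perp\otimes E_\infty$ satisfy $\Lambda_V(E_\infty)\eta=0$. By \eqref{eq:mv} it is the restriction of some $u\in H^q(M;E_\infty)$. We claim that $u$ extends over $W$. By Poincar\'e duality and the injectivity of $\KK/\cA$, it suffices to show that $(u\cup w)[M]=0$ for all $w\in H^{q+1}(W;E')$.

The representation $E'\otimes\KK$ is good, so $w$ is the Bockstein of some $u'\in H^q(W;E'_\infty)$. The restriction of $u'$ to $\hat\Sigma$ lies in $U_{Z^{-1}}\otimes E'_\infty$. By Lemma~\ref{lem:bockstein}, $w|_M$ is Poincar\'e dual to the image of some $a\in U_{Z^{-1}}\otimes E'$. Therefore $(u\cup w)[M]=\pm\langle\eta,a\rangle=0$, which proves the claim.

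It follows that $\eta\in U_Z\otimes E_\infty$. So $\Lambda_P(E_\infty)$ has the same kernel for $P=U_{Z^{-1}}^\perp$ and for $P=U_{Z^{-1}}^\perp\cap U_Z$. By the Smith normal form, the length of this kernel is the order of vanishing of $\Delta_G^P$ along $Z$. The quotient of the two polynomials is $\Delta_G^X$, which therefore has order zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathfrak S$ be a Sylow pro-$2$ subgroup of $\Gal(\Qb/\Q)$. Its fixed field is a union of number fields of odd degree. By Lemma~\ref{lem:odd} and Galois descent, it suffices to find an $\mathfrak S$-invariant submodule of $\ol V$ which equals its orthogonal complement.

Let $U_0$ be maximal among the $\mathfrak S$-invariant isotropic submodules of $\ol V$, and put $V'=U_0^\perp/U_0$. Then $V'$ has no nonzero $\mathfrak S$-invariant isotropic submodule. We assume that $V'\ne0$ and derive a contradiction.

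The socle of $V'$ is $\mathfrak S$-invariant, so it meets its orthogonal complement trivially. That complement has zero socle and is therefore zero. Thus $V'$ is semisimple. Its isotypic components $V'[S_1]$ and $V'[S_2]$ are orthogonal unless $S_2\cong S_1^*$. Primitive modules are defined over $\Q$ and are not self-dual, so they do not occur in $V'$.

Let $S$ be a simple summand of $V'$. It is integral. Choose a regular $2$-cover $G$ and a component $Z_0\subset T_G$ as in Proposition~\ref{prop:isolated}, and use this $G$ in the constructions above. Let $U'_Z$ be the image of $U_Z\cap U_0^\perp$ in $V'$. These submodules satisfy $U'_{\sigma Z}=\sigma U'_Z$ for $\sigma\in\mathfrak S$. They also have properties (1)--(3) of Proposition~\ref{prop:UZ}. For (3), note that by \eqref{eq:reduce} the new quotient is a subquotient of the old one.

The pro-$2$ group $\mathfrak G=\mathfrak S\times\Pi\times\{\pm1\}$ acts on pairs consisting of an isomorphism class of simple modules and an irreducible hypersurface in $T$ or $T_G$, by
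\[
\sigma(S,Z)=(\sigma S,\sigma Z),\qquad g(S,Z)=(S,gZ),\qquad -1\cdot(S,Z)=(S^*,Z^{-1}).
\]
By \eqref{eq:dual}, every pair in the orbit of $(S,Z_0)$ satisfies the conclusion of Proposition~\ref{prop:isolated}.

The kernel of $T\to T_G$ has odd order and permutes the components of the preimage of $Z_0$ transitively. So the number of these components is odd, and the stabilizer of $(S,Z_0)$ in $\mathfrak G$ fixes one of them, say $Z$. Let $\Omega$ be the orbit of $(S,Z)$. By the choice of $Z$, it maps bijectively onto the orbit of $(S,Z_0)$. Define
\[
U=\sum_{(S_1,Z_1)\in\Omega}U'_{Z_1}\cap V'[S_1].
\]
This is an $\mathfrak S$-invariant submodule of $V'$.

We first show that $U$ is isotropic. The summands given by $(S_1,Z_1)$ and $(S_2,Z_2)$ are orthogonal unless $S_2\cong S_1^*$. In that case $(S_1,gZ_2^{-1})\in\Omega$ for all $g\in\Pi$. If $gZ_2^{-1}=Z_1$, then $1\in Z_1\cdot gZ_2$. Otherwise $Z_1$ and $gZ_2^{-1}$ map to different components of the zero set of $\Delta_G^{S_1}$ in $T_G$. They are then not parallel, so $Z_1\cdot gZ_2$ is dense. Thus property (2) applies, and the two summands are orthogonal.

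We next show that $U\ne0$. Otherwise $U'_Z\cap V'[S]=0$ and $U'_{Z^{-1}}\cap V'[S^*]=0$. The second equality gives $V'[S]\subset(U'_{Z^{-1}})^\perp$. By the first, $V'[S]$ embeds in $(U'_{Z^{-1}})^\perp/((U'_{Z^{-1}})^\perp\cap U'_Z)$. Since $\Delta_G^S$ vanishes on $Z$, this contradicts property (3).

So $U$ is a nonzero $\mathfrak S$-invariant isotropic submodule of $V'$, which is the desired contradiction. \qed

\section{Twisted torsion of slice links}\label{sec:torsion}

\subsection{Boundary links}

\begin{proof}[Proof of Theorem~\ref{thm:torsion} (2)]
Let $A$ be the Seifert matrix, and let $\mathbf T=\sum_ie_ix_i$. By \cite[Theorem~6.1]{CF13}, if the rank is $k(m-1)$, then $\det((\a\otimes\psi)(A^t-A\mathbf T))$ is nonzero, and $\tau^{\a\otimes\psi}(L)$ is the product of this determinant and the right side of \eqref{eq:main}.

If $\Phi$ is the unimodular matrix of $\langle\ ,\ \rangle$, then $A=-\Phi s$ and $A^t=\Phi(1-s)$. So the determinant equals $\pm\det\Lambda_V(E)$ for $E=\a\otimes\psi$. By Theorem~\ref{thm:main} there is a rational submodule $U=U^\perp$, and $V/U\cong U^*$. Put $f=\det\Lambda_U(E)$. As $E$ is unitary, $\det\Lambda_U(E^*)=\ol f$. Now \eqref{eq:dual} gives $\det\Lambda_V(E)=dh\,f\ol f$ with $d\in\det\a(\pi(L))$ and $h\in H$.
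\end{proof}

\subsection{Nilpotent representations}
A concordance exterior need not be acyclic relative to one end with coefficients in $\a\otimes\psi$. We therefore compare torsions over the skew field of a nilpotent group, in the spirit of \cite{COT03}, and then specialize.

\begin{proof}[Proof of Theorem~\ref{thm:torsion} (1)]
Let $W$ be the exterior of a concordance from $L$ to the unlink. Write $\partial W=X\cup-X'$, where $X=X_L$ and $X'$ is the unlink exterior. By \cite{St65} the groups of $X$, $W$ and $X'$ have the same lower central quotients. So $\a$ and $\psi$ extend over $W$ and factor through a free nilpotent quotient $N_0$ of $F$. Refining the lower central series, we obtain epimorphisms of torsion-free nilpotent groups
\[
N_0\to N_1\to\dots\to N_r=H\to\dots\to1,
\]
where the kernel of $N_a\to N_{a+1}$ is generated by a central element $z_a\neq 1$.

Let $Q$ be the quotient field of $R$. The ring $Q[N_a]$ is a Noetherian domain. Let $D_a$ be its quotient skew field, with the usual involution, so that $D_r=Q(H)$. The element $u=z_a-1$ is central, $Q[N_a]/(u)=Q[N_{a+1}]$ is a domain, and $\bigcap_n(u^n)=0$. So the $u$-adic valuation extends to $D_a$. Its valuation ring $\RR_a$ has residue skew field $D_{a+1}$ and is invariant under the involution.

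Matrices over $\RR_a$ can be diagonalized. Hence the Betti numbers of a finite free $\RR_a$-complex over $D_a$ are at most those over $D_{a+1}$. If they agree in all degrees, then the homology over $\RR_a$ is free.

For $a\le r$, let $\rho_a\colon\pi_1(W)\to\GL(k,Q[N_a])$ be the unitary representation $g\mapsto\a(g)[g]$, where $[g]$ is the image of $g$ in $N_a$. Thus $\rho_r=\a\otimes\psi$.

\smallskip\emph{Step 1: $(W,X)$ and $(W,X')$ are acyclic with coefficients in $D_0^k$.}
Both pairs are acyclic over $Q$. By the comparison of Betti numbers they are acyclic over $D_0$. Consider the ring homomorphism $Q[N_0]\to M_k(Q[N_0])$ given by $g\mapsto\a(g)g$. With respect to a bi-invariant order on $N_0$, the image of a nonzero element has an invertible leading coefficient (compare \cite{KS24}). This image is therefore not a zero divisor, and so it is invertible over $D_0$. Hence the homomorphism extends to $D_0\to M_k(D_0)$. Applying the extension to chain contractions proves the claim.

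\smallskip\emph{Step 2: the homology of $X$ and $X'$ with coefficients in $\RR_a^k$ is free for $a<r$.}
Since $\psi$ kills no meridian, $H_0(X)$, $H_0(X')$ and the homology of the boundary tori vanish over $D_r^k$. So they vanish over every $D_a^k$ and $\RR_a^k$. As $X'$ is homotopy equivalent to a wedge of $m$ circles and $m-1$ spheres, $b_1(X')=k(m-1)$ over every $D_a^k$. For $X$ we have $b_1=k(m-1)$ when $a=0$ by Step 1, and when $a=r$ by hypothesis. By monotonicity this holds for all $a$. Finally $b_3=0$ and $b_2=b_1$ for both spaces, since the Euler characteristics vanish.

\smallskip\emph{Step 3: the torsions agree over $D_0$.}
Let $\tau_a(X)$ and $\tau_a(X')$ be the torsions in $K_1(D_a)=(D_a^\times)^{\mathrm{ab}}$, computed using dual bases of $H_1$ and $H_2$. As in \cite[Lemma~2.3]{CF13}, they are well defined modulo the subgroup $\mathcal N_a$ generated by $-1$, the classes of the matrices $\rho_a(g)$, and the elements $f\ol f$.

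Over $D_0^k$, the isomorphisms $H_*(X)\cong H_*(W)\cong H_*(X')$ preserve the duality pairings, because $[X]=[X']$ in $H_3(W,\partial X)$. Use corresponding bases. Multiplicativity and Milnor's duality theorem \cite{Mi62,Mi66} give, up to sign and the classes $\rho_0(g)$,
\[
\tau_0(X)\,\tau(W,X)=\tau_0(X')\,\tau(W,X'),\qquad\tau(W,X)=\ol{\tau(W,X')}^{\,-1}.
\]
Hence $\tau_0(X)\equiv\tau_0(X')$ modulo $\mathcal N_0$.

\smallskip\emph{Step 4: specialization.}
Each element of $D_a^\times$ is uniquely of the form $u^nf$ with $f\in\RR_a^\times$. Since $u$ is central, sending it to the residue of $f$ defines a homomorphism $D_a^\times\to D_{a+1}^\times$, and so a map $K_1(D_a)\to K_1(D_{a+1})$. The ring $\RR_a$ is local, so $K_1(\RR_a)$ is generated by units. The map therefore agrees with reduction on classes coming from $K_1(\RR_a)$. As $\ol u=-z_a^{-1}u$, it commutes with the involutions up to sign. So it takes $\mathcal N_a$ into $\mathcal N_{a+1}$.

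By Step 2 we can choose dual homology bases over $\RR_a$. They give torsions in $K_1(\RR_a)$ which map to both $\tau_a$ and $\tau_{a+1}$. By induction, $\tau_r(X)\equiv\tau_r(X')$ modulo $\mathcal N_r$.

The torsion of the unlink is given by \eqref{eq:main} for every unitary representation \cite[Corollary~6.2]{CF13}. Corresponding meridians of the two links are conjugate in $\pi_1(W)$, and $\a(\pi_1(W))=\a(\pi(L))$. This completes the proof.
\end{proof}

\section{Concordance and boundary concordance}\label{sec:example}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $O=O_1\cup O_2\subset S^{2q+1}$ be the unlink, and let $\gamma$ be an unknotted circle in its exterior representing $w=x_1x_2$. Add a small trivial component $O_3$, split from $O\cup\gamma$, with meridian $x_3$. Join $O_2$ to $O_3$ by a band which misses $\gamma$ and follows the word $x_3x_1$. This gives a link $O'$ and a ribbon concordance from $O$ to $O'$ which misses $\gamma\times[0,1]$. The group of the concordance is
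\[
\langle x_1,x_2,x_3\mid x_2=(x_3x_1)x_3(x_3x_1)^{-1}\rangle=\langle x_1,x_3\rangle .
\]
The word does not involve $x_2$, so the band can be chosen to miss the interior of the ball bounded by $O_2$. Retracting this ball along the band shows that $O'$ is again the unlink. Since the concordance is ribbon, the group of $O'$ maps onto $\langle x_1,x_3\rangle$. Both groups are free of rank two, so this map is an isomorphism. After renaming $x_3$ as $x_2$, the circle $\gamma$ represents
\[
w'=x_1(x_2x_1)x_2(x_2x_1)^{-1}
\]
in the group of $O'$.

Let $J\subset S^{2q+1}$ be a knot with middle dimensional Alexander polynomial $\Delta(t)=t^4-t^2+1$. Such a knot exists for every $q$ by \cite{Le69}. Replace a tubular neighborhood of $\gamma$ by the exterior of $J$. The ambient manifold is still $S^{2q+1}$, and $O$ and $O'$ become concordant links $L$ and $L'$. The degree one maps to the unlink exteriors give epimorphisms onto $F$ which send meridians to the generators, so $L$ and $L'$ are boundary links.

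Any two such epimorphisms for a given link have the same kernel by \cite{St65}. They thus differ by an automorphism of $F$ acting trivially on $H_1$. Since $m=2$, this automorphism is inner by Nielsen's theorem. So the following computation applies to the Seifert modules $V$ and $V'$ of arbitrary Seifert surfaces for $L$ and $L'$.

The matrix $\Lambda_V$ over $\Q[F]$ presents $H_q$ of the $F$-cover of $M$ (see \eqref{eq:mv} and \cite{Le07}). By the Mayer--Vietoris sequence, this module is induced from the Alexander module of $J$ along $\langle w\rangle\subset F$. For a free $\C[t^{\pm1}]$-module $E$ of finite rank with an $F$-action, comparing orders gives
\[
\det\Lambda_V(E)\doteq\det(\Delta(w)|E),\qquad\det\Lambda_{V'}(E)\doteq\det(\Delta(w')|E).
\]
Map $x_1\mapsto(12)$ and $x_2\mapsto(23)$, and use the two-dimensional orthogonal representation of the symmetric group $S_3$. Multiply the action of $x_1$ by $t$ to obtain a unitary representation $E$. In $S_3$ the word $w$ becomes a $3$-cycle and $w'$ becomes trivial. With $\omega=e^{2\pi i/3}$ we get
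\[
\det\Lambda_V(E)\det\Lambda_{V'}(E)\doteq\Delta(\omega t)\,\Delta(\ol\omega t)\,\Delta(t)^2 .
\]
This polynomial vanishes to order three at $t=e^{2\pi i/12}$.

If $L$ and $L'$ were boundary concordant, then $V\oplus-V'$ would be metabolic for suitable Seifert surfaces \cite{Ko87}. By \eqref{eq:dual} the product above would be of the form $f\ol f$ up to a unit. It would then vanish to even order at every point of the unit circle, which is a contradiction.
\end{proof}

\end{document}
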